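\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{sublemma}{}[theorem]

\newcommand{\sn}[1]{\langle #1\rangle}
\newcommand{\cM}{\mathcal{M}}
\setlist[enumerate]{label=\textup{(\roman*)}}

\begin{document}

\title[Binary Matroids with No $M(K_5)$-Minor]{The Critical Exponent and Growth Rate of Binary Matroids with No $M(K_5)$-Minor}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
In 1980, Walton and Welsh conjectured that every loopless binary matroid with no $M(K_5)$-minor has critical exponent at most three. Kung obtained the bound eight by showing that a simple rank-$r$ matroid of this kind has at most $8r$ elements. This paper proves the Walton--Welsh conjecture. It also proves the conjecture that the maximum number of elements is $\lfloor 9r/2\rfloor-6$ for $r\geq 3$, and finds all the extremal matroids. Both results follow from the bound $3r$, which we establish for the vertically $4$-connected members of the class.
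\end{abstract}

\maketitle

\section{Introduction}

Our goal is to find the counterpart for binary matroids of the following theorem, which Wagner \cite{Wag} showed to be equivalent to the Four Color Theorem.

\begin{theorem}\label{graph}
Every loopless graph with no $K_5$-minor is $4$-colorable.
\end{theorem}

Let $M$ be a loopless matroid represented in a vector space $V$ over $GF(2)$. Its \emph{critical exponent} $c(M;2)$ is the least $k$ such that some linear map from $V$ to $GF(2)^k$ is non-zero on every element of $M$. A graph $G$ is $2^k$-colorable exactly when $c(M(G);2)\leq k$. Thus Theorem~\ref{graph} says that loopless graphic matroids with no $M(K_5)$-minor have critical exponent at most two.

The bound two fails for binary matroids, since both $F_7$ and the bond matroid of the Petersen graph have critical exponent three. Walton and Welsh \cite{WW} conjectured that the correct bound is three (see also \cite[Section~15.3]{Ox}). Kung \cite{K87} proved that a simple rank-$r$ binary matroid with no $M(K_5)$-minor has at most $8r$ elements, and hence has critical exponent at most eight. We know of no later improvement to either bound. Our main result settles the conjecture.

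\begin{theorem}\label{main}
If $M$ is a loopless binary matroid with no $M(K_5)$-minor, then $c(M;2)\leq 3$.
\end{theorem}

Most of the work goes into the next theorem. The bound in it is attained by the $12$-element matroid $C_{12}$ that is obtained from $PG(3,2)$ by deleting a line.

\begin{theorem}\label{density}
If $M$ is a simple vertically $4$-connected binary matroid with no $M(K_5)$-minor, then $|E(M)|\leq 3r(M)$.
\end{theorem}

Theorem~\ref{density} also determines the growth rate of the class. The formula and the extremal examples below are recorded as a conjecture by Kung, Mayhew, Pivotto, and Royle \cite[Table~1]{KMPR}.

\begin{theorem}\label{growth}
For $r\geq 3$, the maximum number of elements in a simple rank-$r$ binary matroid with no $M(K_5)$-minor is $\lfloor 9r/2\rfloor-6$. The matroids attaining the maximum are exactly those that are built, by generalized parallel connections across triangles, from copies of $C_{12}$ and at most one copy of $F_7$.
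\end{theorem}

A \emph{cycle} of a binary matroid is a disjoint union of circuits. Dualizing Theorem~\ref{main} gives the following extension of Jaeger's $8$-Flow Theorem \cite{Jae}.

\begin{corollary}
If a binary matroid has no coloops and no $M^*(K_5)$-minor, then its ground set is a union of three cycles.
\end{corollary}

Our method comes from Mizell and Oxley's determination \cite{MO} of the unavoidable minors of simple matroids whose cocircuits all have at least four elements. They use minimality to force many triangles and orthogonality to locate them. They then use Geelen, Gerards, and Whittle's form of Tutte's Linking Theorem to move a distant triangle into the guts of a $3$-separation, where it completes a forbidden minor. We carry this out one rank higher, moving copies of $M(K_4)$ into the guts of $4$-separations.

Several other ideas are borrowed. Contracting an element that is in few triangles is Mader's method \cite{Mad}, and counting the triangles that meet a cocircuit is Kung's \cite{K86,K87}. Allowing low-order separations provided one side is sparse follows Thomas and Wollan \cite{TW}. Rooted $K_4$-minors in graphs, the model for Lemma~\ref{rich}, are treated in \cite{FW}. The step from Theorem~\ref{density} to Theorem~\ref{main} adapts Jaeger's argument.

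Among earlier results, Kung \cite{K86} obtained the bounds $3r-3$ and $4r-5$ when, besides $M(K_5)$, one excludes $F_7$ or a certain $10$-element matroid, respectively. Mayhew, Royle, and Whittle \cite{MRW} proved the analogs of Theorems~\ref{main} and~\ref{growth} for $M(K_{3,3})$ from a decomposition theorem. As discussed in \cite{MR}, such a theorem for $M(K_5)$ appears to be much harder to obtain. Chun and Oxley \cite{CO} studied internally $4$-connected binary matroids in which every element is in exactly three triangles, and Nelson, Norin, and Rivera Omana \cite{NNR} bounded the density when a larger clique is excluded. Our proofs use no structure theorem, no computation, and not the Four Color Theorem.

\section{Preliminaries}

Undefined terms are as in \cite{Ox}. We view a simple binary matroid as a finite set $E$ of non-zero vectors over $GF(2)$, and write $\cM$ for the class of such sets with no $M(K_5)$-minor. The span of $X$ is $\sn{X}$. A \emph{point} is any non-zero vector, while an \emph{element} is a member of $E$. \emph{Lines} and \emph{planes} are subspaces of dimensions two and three. When a subspace is treated as a set of points, the zero vector is omitted. A plane is \emph{dense} if it contains at least six elements. A circuit is \emph{long} if it has at least four elements.

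For $Y\subseteq E$, let $E/Y$ be the set of non-zero images of elements modulo $\sn{Y}$. Thus contraction includes simplification. We say that $Y$ is \emph{skew} to a subspace $U$ if $\sn{Y}\cap U=\{0\}$, and then we identify $U$ with its image. The \emph{degree} $d(x)$ of an element $x$ is the number of triangles containing it, so
\[|E/x|=|E|-1-d(x).\]

A \emph{separation} of $E$ is a pair $(V_1,V_2)$ of proper subspaces of $\sn{E}$ whose union contains $E$. Its \emph{guts} is $V_1\cap V_2$, and its \emph{order} is the dimension of the guts. We say that $E$ is \emph{vertically $k$-connected} if it has no separation of order less than $k-1$; equivalently, the matroid has no vertical $j$-separation with $j<k$. The \emph{side} $V_1$ has \emph{interior} $E-V_2$ and \emph{depth} $\dim V_1-\dim(V_1\cap V_2)$. Its \emph{excess} is the size of its interior minus three times its depth.

We record five elementary facts. In (S1), (S4), and (S5), the pair $(V_1,V_2)$ is a separation of $E$ with guts $Q$.

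\begin{enumerate}[label=(S\arabic*)]
\item Let $W_1$ and $W_2$ be proper subspaces of $V_1$ that cover $E\cap V_1$, with $Q\subseteq W_2$. Then $(W_1,W_2+V_2)$ is a separation of $E$ with guts $W_1\cap W_2$, and the interior of $W_1$ is $(E\cap V_1)-W_2$.
\item The separations of $E/x$ of order $k$ are the images of the separations of $E$ of order $k+1$ whose guts contain $x$.
\item Two proper subspaces of a line do not cover it. Two proper subspaces of a plane cover at most five of its points; if they cover a $4$-circuit, then they are distinct lines.
\item Every triangle that meets the interior of $V_1$ lies in $V_1$.
\item Suppose $Q$ is a plane. Let $W_1$ and $W_2$ be subspaces of $V_2$ that cover $E\cap V_2$ and meet $Q$ in distinct lines, and let $k=\dim(W_1\cap W_2)$. Then $k\geq1$. If $\dim W_2>k+1$, then $(V_1+W_1,W_2)$ is a separation of $E$ of order $k+1$.
\end{enumerate}

For disjoint sets $X$ and $X'$ in a matroid $M$, let $\kappa_M(X,X')$ be the minimum of $r(Z)+r(E(M)-Z)-r(M)$ over all $Z$ with $X\subseteq Z\subseteq E(M)-X'$. The following theorem is due to Geelen, Gerards, and Whittle \cite{GGW} (see also \cite[Theorem~8.5.7]{Ox}).

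\begin{theorem}\label{ggw}
For disjoint sets $X$ and $X'$ in a matroid $M$, there is a minor $N$ of $M$ on $X\cup X'$ with $N|X=M|X$, $N|X'=M|X'$, and $\kappa_N(X,X')=\kappa_M(X,X')$.
\end{theorem}

We use it in the following geometric form.

\begin{lemma}\label{link}
Let $E$ be a set of points in a space $V$, and let $U$ and $U'$ be subspaces of $V$. Suppose that $\dim(W\cap W')\geq\dim U$ whenever $W\supseteq U$ and $W'\supseteq U'$ are subspaces of $V$ that cover $E$. Then there is a subset $Y$ of $E$, skew to each of $U$ and $U'$, such that $U\subseteq U'+\sn{Y}$.

If, in addition, $\dim U\geq2$ and $U'$ is spanned by a circuit of $E$, then there is a subset $Y'$ of $E$, skew to $U$, such that $E/Y'$ has a circuit whose span is $U$.
\end{lemma}

\begin{proof}
Adjoin bases $X$ and $X'$ of $U$ and $U'$ as new elements, allowing parallel pairs. Then $\kappa(X,X')\geq\dim U$, and we take $Y$ to be the set contracted in Theorem~\ref{ggw}. If $U'=\sn{C}$ for a circuit $C$, then, after contracting $Y$, contract also a subset of $C$ that extends a basis of $U$ to a basis of $U'$. What remains of $C$ is the required circuit.
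\end{proof}

A side of a separation of order two is \emph{bare} if it is a plane whose only elements are three independent interior elements. A bare side has excess zero and, by (S4), its elements have degree zero. The next lemma is a version of the fact that the parts of a $3$-sum are minors \cite[(4.1)]{Sey}.

\begin{lemma}\label{fill}
Let $(V_1,V_2)$ be a separation of a set $F$ of least possible order $k$, and suppose $k\leq 2$. Let $L$ be its guts and let $F-V_2\subseteq X\subseteq F\cap V_1$.
\begin{enumerate}
\item If $k\leq1$ or $X$ is dependent, then $L\subseteq X/Y$ for some subset $Y$ of $X$ that is skew to $L$.
\item If $k=2$ and $X$ is independent, then $X=F-V_2$ and $|X|=\dim V_1=3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A=F-V_2$. As $(\sn{A},V_2)$ is a separation, $A$ spans $V_1$. Part (i) is trivial when $k=0$. When $k=1$, write the point of $L$ as the sum of an independent subset of $A$, and contract all but one member of that subset. Now let $k=2$ and let $C$ be a circuit of $X$. If subspaces $W\supseteq L$ and $W'\supseteq C$ of $V_1$ cover $X$ and $\dim(W\cap W')\leq1$, then both are proper, and (S1) contradicts the choice of $k$. Hence (i) follows from Lemma~\ref{link}.

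In (ii), $X=A$ because $A$ spans $V_1$. The matroid represented by $A$ modulo $L$ has corank two. Each of its cocircuits $C^*$ is the complement in $F$ of a hyperplane $H$ of $\sn{F}$. Moreover $|C^*|\geq3$, for otherwise $(\sn{C^*},H)$ is a separation of order at most one. A cosimple binary matroid of corank two has at most three elements. Since $\dim V_1>k$, part (ii) follows.
\end{proof}

A \emph{rooted set} is a pair $(E,P)$ where $P$ is a plane, the \emph{root}, which need not be contained in $E$. Its \emph{span} is $\sn{E\cup P}$, its \emph{interior} is $E-P$, and its \emph{depth} is $\rho=\dim\sn{E\cup P}-3$. Its \emph{excess} is $|E-P|-3\rho$ and its \emph{weight} is $|E|-3\rho$.

A \emph{rooted minor} of $(E,P)$ is a pair $(F,P)$ with $E\cap P\subseteq F\subseteq E/Y$ for some subset $Y$ of $E$ that is skew to $P$. We then call $F\cap P$ a \emph{trace} of $(E,P)$. A rooted set is \emph{rich} if it has a trace with at least six points. An \emph{apex} is a rooted set of depth one whose interior has rank four. A rooted set \emph{has an apex} if one of its rooted minors is an apex.

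Suppose that $(V_1,V_2)$ is a separation of $E$ whose guts is a plane $Q$. A subset of $V_1$ that is skew to $Q$ is skew to $V_2$. Thus, if we replace $(E\cap V_1,Q)$ by a rooted minor or by a trace, we obtain a minor of $E$ in which $E\cap V_2$ is preserved.

\begin{lemma}\label{apex}
Let $(E,P)$ be a rooted set, and let $A$ be a component of the matroid represented by $E-P$ modulo $P$. If $P\subseteq\sn{A}$, then $(E,P)$ has an apex.
\end{lemma}

\begin{proof}
We may assume that $E-P=A$, and we argue by induction on $|A|$. Let $N$ be the matroid represented by $A$ modulo $P$. If $r(N)=1$, then $(E,P)$ is an apex, so let $r(N)\geq2$. If $N/a$ is connected for some $a$, then it is loopless and we apply induction to $(E/a,P)$. Otherwise $N\backslash a$ is connected for every $a$. By induction, we may then assume that $P\not\subseteq\sn{A-a}$ for every $a$, so $A$ is independent. Hence $N^*$ is a connected binary matroid of rank three with at least five elements. It has a $4$-circuit, and deleting an element $a$ outside that circuit leaves it connected. Thus $N/a$ is connected, a contradiction.
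\end{proof}

\begin{lemma}\label{four}
Let $(E,P)$ be an apex with interior $S$.
\begin{enumerate}
\item Suppose $E\in\cM$ and $P-z\subseteq E$ for a point $z$ of $P$. Then $z\notin E$, no four distinct elements of $S$ have sum $z$, and $S$ meets at most three cosets of $\sn{z}$. In particular, $|S|\leq6$.
\item If $|E|\geq9$, then $(E,P)$ is rich.
\item If every element of $S$ has degree at least three, then $|E|\geq10$.
\end{enumerate}
\end{lemma}

\begin{proof}
Four distinct points outside $P$ are independent exactly when their sum is non-zero. In that case, their six pairwise sums are the points of $P$ other than the sum of all four, and these ten points form $M(K_5)$. This gives the first two assertions of (i). If $S$ meets all four cosets of $\sn{z}$ outside $P$, choose an element from each. Their sum is $0$ or $z$. If it is $0$, then $S$ has a fifth element, and exchanging it for the chosen element in its coset gives sum $z$. Thus (i) holds.

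Let $m=|S|$ and $T=P-E$. Contracting an element $s$ of $S$ gives a trace that omits a point $t$ of $T$ only if $s+t\notin S$. For each $t$, this happens for at most $8-m$ choices of $s$. In (ii), $|T|\leq m-2$. If $m\geq5$, then $(8-m)(m-2)<2m$, so some trace omits at most one point. If $m=4$, the same is true because one of any two points of $P$ is a sum of two elements of $S$.

For (iii), note that each triangle meeting $S$ has exactly one element in $P$. Thus $|E\cap P|\geq3$, which suffices when $m\geq7$. If $|E\cap P|=3$, then $S$ is a union of cosets of $\sn{E\cap P}$, so $m\neq6$. If $m=5$, then $S$ consists of a $4$-circuit $C$ and one more element $s$, and the pairwise sums from $C$ form a line $L$. The triangles containing $s$ give three elements of $P-L$, and those containing an element of $C$ give two elements of $L$. Finally, if $m=4$, then all six pairwise sums from $S$ are elements.
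\end{proof}

\begin{lemma}\label{glue}
Let $(E_1,P)$ and $(E_2,P)$ be rooted sets whose spans meet in $P$, with $E_1\cap P=E_2\cap P$ and $E_1\cup E_2\in\cM$. Suppose $(E_2,P)$ has an apex. Then $P$ is not a trace of $(E_1,P)$. If $(E_1,P)$ is an apex and $|E_1|\geq10$, then $|E_1\cap P|=4$, $|E_1-P|=6$, and $(E_2,P)$ is not rich.
\end{lemma}

\begin{proof}
The first assertion follows from Lemma~\ref{four}(i). For the second, let $S=E_1-P$, $m=|S|$, and $T=P-E_1$, so $|T|\leq m-3$. Let $H$ consist of the $8-m$ points of $\sn{S}$ outside $P\cup S$. As $P$ is not a trace, every $s$ in $S$ satisfies $s+t\in H$ for some $t$ in $T$. Each $t$ accounts for at most $|H|$ elements $s$, and for at most $|H|-2$ if $t$ is a sum of two points of $H$. Thus $m\leq(8-m)(m-3)$, so $m\leq6$.

If $m=4$, then $T=\{t\}$ and $t$ is not a sum of two elements of $S$. Hence it is the sum of all four, contradicting Lemma~\ref{four}(i). If $m=5$, then the sum of the three points of $H$ is in $S$. Thus some point of $T$ is a sum of two points of $H$, and $T$ accounts for at most four elements of $S$, a contradiction. Hence $m=6$, $|T|=3$, and the sum of the two points of $H$ is in $E_1\cap P$.

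Suppose $(E_2,P)$ has a trace containing $P-z$. By Lemma~\ref{four}(i), $z\notin E_1$ and $H$ is a coset of $\sn{z}$. Then $z$ is the sum of the two points of $H$, a contradiction.
\end{proof}

\begin{lemma}\label{c12}
Let $E$ be a member of $\cM$ of rank four. Then $|E|\leq12$, with equality only for $C_{12}$, which is in $\cM$. If $E$ is vertically $4$-connected and all its degrees are at least three, then $E$ is $C_{12}$ or a single-element deletion of $C_{12}$.
\end{lemma}

\begin{proof}
The copies of $M(K_5)$ in $PG(3,2)$ are the complements of the $5$-circuits, so $C_{12}\in\cM$. A set of points containing no $3$- or $4$-circuit is contained in a $5$-circuit. Hence $E$ avoids a line or a $4$-circuit. In the second case, $E$ is covered by two planes, so $|E|\leq11$ and $E$ is not vertically $4$-connected.

Now let $E\subseteq C_{12}$ and let all degrees be at least three. The set $C_{12}$ consists of three cosets of the deleted line, each triangle meets all three, and each point is in four triangles. Thus $E$ has at least three elements in each coset. Suppose $E$ omits two points $u$ and $v$ of $C_{12}$. Choose an element $w\neq u+v$ in a coset containing neither. Then $d(w)\leq2$, a contradiction.
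\end{proof}

\begin{lemma}\label{degree}
Suppose that an element $x$ of $E$ is in no dense plane, and let $y\in E-x$. The degree of the image of $y$ in $E/x$ is at least $d(y)$ if $x+y\notin E$, and at least $d(y)+d(x+y)-2$ if $x+y\in E$.
\end{lemma}

\begin{proof}
Triangles avoiding $x$ map to triangles. Two with the same image would lie, together with $x$, in a dense plane.
\end{proof}

\section{Structural Lemmas for Binary Matroids}

We first describe how the lemmas of this section fit together. In a smallest counterexample to Theorem~\ref{density}, we would like to contract any element of degree at most two. Doing so may create a separation of order two, so we need to control the sides of separations of order three. Lemmas~\ref{basic}--\ref{rich} do this. They show that a side of weight at least six can be contracted to put $M(K_4)$ in its guts, and that a side of smaller weight can be contracted into its guts at a cost of at most three elements per unit of rank. Lemmas~\ref{planes}--\ref{three} treat matroids in which all degrees are at least three, and show that the vertically $4$-connected ones in $\cM$ have rank at most five. Lemma~\ref{root} combines the two parts.

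A \emph{fragment} of a rooted set $(E,P)$ is a separation $(V_1,V_2)$ of $E\cup P$ with $P\subseteq V_2$. By (S3), every separation of $E\cup P$ is a fragment, possibly after interchanging its sides. The interior and excess of the fragment are those of $V_1$. We call $(E,P)$ a \emph{patch} if every fragment has order at least two, and every fragment of order two has excess at most zero. This property does not depend on $E\cap P$, and every apex has it.

A patch is \emph{tidy} if $E\cap V_1$ is independent for every fragment $(V_1,V_2)$ of order two. By Lemma~\ref{fill}(ii), each such $V_1$ is then bare; here only members of $E$ count as elements. If $(V_1,V_2)$ is a fragment of order three with guts $Q$, then $(E\cap V_1,Q)$ is a \emph{subpatch}. By (S1), a subpatch of a patch is a patch of smaller positive depth, and a subpatch of a tidy patch is tidy. A patch is \emph{reducible} if it has a rooted minor that is a patch of smaller depth and no smaller weight.

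\begin{lemma}\label{basic}
\leavevmode
\begin{enumerate}
\item A patch of positive depth has an apex if its excess is positive, or if it has no fragment of order two, or if it is tidy and its root is dense.
\item A patch that is not tidy is reducible.
\item If a side of a separation of order two has positive excess, then its interior contains a long circuit.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that the patch $(E,P)$ has no apex. By Lemma~\ref{apex}, each component $A$ of $E-P$ modulo $P$ gives a fragment $(\sn{A},\sn{(E-A)\cup P})$ whose guts is a proper subspace of $P$, and hence a line. The excesses of these fragments sum to the excess of the patch. As every line in a dense plane contains an element, each hypothesis in (i) gives a contradiction.

For (ii), take a fragment $(V_1,V_2)$ of order two such that $E\cap V_1$ is dependent and $V_2$ is minimal. Let $L$ be its guts and $F=(E\cap V_2)\cup L$. By Lemma~\ref{fill}, $(F,P)$ is a rooted minor, and it has smaller depth and no smaller weight. Let $(W_1,W_2)$ be a fragment of $(F,P)$ of order at most two. If $L\subseteq W_1$, then, by (S1), $(W_1+V_1,W_2)$ contradicts the choice of $V_2$. Thus $L\subseteq W_2$, and $(W_1,W_2+V_1)$ is a fragment of $(E,P)$ with the same order and excess as $(W_1,W_2)$. Hence $(F,P)$ is a patch.

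For (iii), let $\rho$ be the depth. If $\rho=1$, the interior is a $4$-circuit. A simple binary matroid with no long circuit is a direct sum of points and triangles. If its rank is at most $\rho+2$, then it has at most $3(\rho+2)/2$ elements, and this is at most $3\rho$ when $\rho\geq2$.
\end{proof}

\begin{lemma}\label{tidy}
Let $(E,P)$ be a tidy patch.
\begin{enumerate}
\item If $E$ has a dense plane, then $(E,P)$ is rich.
\item If $E$ has a long circuit, then some trace contains a $4$-circuit.
\item If some subpatch is rich, or has an apex, then the same holds for $(E,P)$.
\item If $P$ is dense and $(V_1,V_2)$ is a fragment of order three with guts $Q$, then $(E\cap V_2,Q)$ is rich and has an apex.
\item If $P$ is dense, $E\in\cM$, and the depth is positive, then $E$ contains no plane.
\end{enumerate}
\end{lemma}

\begin{proof}
By tidiness, Lemma~\ref{link} applies with $U=P$ whenever $U'$ has dimension at least four or is a plane containing a circuit of $E$. This gives (i) and (ii). For a fragment $(V_1,V_2)$ with guts a plane $Q$, take $U'=V_1$. The resulting set $Y$ avoids $V_1$, so $Y\subseteq V_2$ and
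\[P\subseteq (V_1+\sn{Y})\cap V_2=Q+\sn{Y}.\]
Thus contracting $Y$ preserves $E\cap V_1$ and identifies $P$ with $Q$. This proves (iii) and the first part of (iv).

Suppose $P$ is dense and $Q\neq P$. Choose $Y$ minimal subject to identifying $P$ with $Q$, and let $y\in Y$. In $E/(Y-y)$, the planes $P$ and $Q$ meet in a line, and $y$ is in $(P+Q)-(P\cup Q)$. The elements of $P-Q$ span $P$, so together with $y$ they form the interior of an apex with root $Q$. If instead $Q=P$, then $(E\cap V_2,P)$ is itself a subpatch, and it has an apex by Lemma~\ref{basic}(i). Thus (iv) holds.

In (v), suppose that $E$ contains a plane $Q$. The same argument, with $U'=Q$, shows that $(E,Q)$ has an apex. This contradicts Lemma~\ref{four}(i).
\end{proof}

\begin{lemma}\label{degrich}
Let $(E,P)$ have positive depth, and let $E\cup P$ be vertically $4$-connected. If every interior element has degree at least three in $E$, then $(E,P)$ is rich.
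\end{lemma}

\begin{proof}
We use induction on the depth. At depth one, apply Lemma~\ref{four}(ii) and (iii). At greater depth, we may assume, by Lemma~\ref{tidy}(i), that no plane is dense. By (S1) and (S4), every subpatch satisfies the hypotheses, so, by Lemma~\ref{tidy}(iii), we may assume that there is no subpatch. For an interior element $x$, it now follows from (S2) and Lemma~\ref{degree} that $(E/x,P)$ satisfies the hypotheses.
\end{proof}

Let $\mathsf R(\rho)$ be the statement that every patch of depth at most $\rho$ and weight at least six is rich. We prove this for all $\rho$ in Lemma~\ref{rich}. From then on, the next two lemmas hold unconditionally.

\begin{lemma}\label{flex}
Assume $\mathsf R(\rho)$. Let $(E,P)$ be a patch of depth at most $\rho$, with excess $e$ and weight $w$.
\begin{enumerate}
\item If $T\subseteq P$ and $|T|\leq e+1$, then some trace omits at most one point of $T$.
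\item If $w\leq6$, then some trace has at least $w$ points. If $(E,P)$ also has an apex, then this trace can be chosen to meet any prescribed pair of points of $P$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), the patch $((E-P)\cup(P-T),P)$ has weight at least six. Contract in $E$ the set that shows this patch to be rich.

In (ii), suppose first that $e\geq1$. As $|P-E|\geq e+1$, we can apply (i) to a subset $T$ of $P-E$ of size $e+1$, chosen to contain the prescribed pair if that pair avoids $E$. If $e\leq0$, then every trace is large enough. Moreover, one point of the pair is the sum of two interior elements of any given apex, and so lies in a trace.
\end{proof}

\begin{lemma}\label{reduce}
Let $\rho\geq2$ and assume $\mathsf R(\rho-1)$. Let $(E,P)$ be a tidy patch of depth $\rho$ such that $E$ contains no plane and every subpatch has weight at most six. If some interior element has degree at most two, then $(E,P)$ is reducible.
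\end{lemma}

\begin{proof}
Assume that $(E,P)$ is not reducible. Let $w$ be its weight, and let $x$ be an interior element with $d(x)\leq2$. Then $(E/x,P)$ has weight at least $w$, so it is not a patch. By (S2) and tidiness, it has no fragment of order less than two. Hence it has a fragment of order two with positive excess. By Lemma~\ref{basic}, the corresponding subpatch of $(E,P)$ has both a long circuit and an apex.

Among the fragments $(V_1,V_2)$ of order three whose subpatches have a long circuit and an apex, choose one with $\dim V_1$ largest. Let $Q$ be its guts and $w_1$ the weight of its subpatch. This subpatch has a trace $D$ that contains a $4$-circuit and satisfies $|D|\geq w_1$. Indeed, use Lemma~\ref{tidy}(ii) when $w_1\leq4$, and Lemma~\ref{flex}(ii) otherwise. Let $E'=(E\cap V_2)\cup D$. Then $(E',P)$ has span $V_2$ and weight at least $w$, so it is not a patch. Let $(W_1,W_2)$ be a fragment that shows this, and let $k$ be its order.

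\begin{sublemma}\label{top}
$W_1\cap Q$ and $W_2\cap Q$ are distinct lines, $k=2$, and $W_2=P$.
\end{sublemma}

If $Q\subseteq W_2$, then $(W_1,W_2+V_1)$ is a fragment of $(E,P)$ with the same order and excess, which is impossible. If $Q\subseteq W_1$, then $(W_1+V_1,W_2)$ contradicts tidiness. Thus (S3) gives the first assertion. If $k=1$, then (S5) contradicts tidiness, so $k=2$. If $W_2\neq P$, then $(V_1+W_1,W_2)$ is a fragment of order three by (S5). Its subpatch has $(E\cap V_1,Q)$ as a subpatch, so it has a long circuit and, by Lemma~\ref{tidy}(iii), an apex. This contradicts the choice of $V_1$, so \ref{top} holds.

Put $R=P+Q$, $U_1=V_1$, and $U_2=W_1$. For each $i$, let $P_i=U_i\cap R$ and $E_i=E\cap U_i$. Then $\dim R=4$, $P_1=Q$, and $E\subseteq U_1\cup U_2\cup P$. The three planes $P$, $P_1$, and $P_2$ meet pairwise in distinct lines through a point $h$. Each has two points that lie in neither of the others; call these its \emph{private} points. Either $(E_2,P_2)$ has depth zero, or it is the subpatch given by $(U_2,U_1+P)$. In both cases, its weight is at most six.

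\begin{sublemma}\label{private}
For each $i$, some trace of $(E_i,P_i)$ contains a private point and has size at least the weight of $(E_i,P_i)$.
\end{sublemma}

For $i=1$, this is Lemma~\ref{flex}(ii). Let $e_2$ be the excess of $(E_2,P_2)$. The fragment $(W_1,P)$ of $(E',P)$ has positive excess, so
\[e_2+|(E'\cap P_2)-P|\geq4.\]
Thus $e_2>0$, or $E$ contains a private point of $P_2$. In either case, \ref{private} follows from Lemmas~\ref{basic}(i) and~\ref{flex}(ii).

\begin{sublemma}\label{bothprivate}
$E$ contains a private point of each of $P_1$ and $P_2$.
\end{sublemma}

Suppose that $E$ contains no private point of $P_i$, and let $\{i,j\}=\{1,2\}$. Replace $E_j$ by a trace from \ref{private}, with private point $y$. The resulting rooted set $(F,P)$ has weight at least $w$. A triangle of $F$ that contains $y$ and is not in $P_j$ would have one element in $P$ and one in $U_i-P$, and the latter would be a private point of $P_i$. Thus all triangles containing $y$ lie in $P_j$. Hence either $y$ has degree at most two, or $P_j\subseteq F$. In the second case, $y$ has degree three and $(F,P)$ has weight greater than $w$. Therefore $(F/y,P)$ has weight at least $w$. Contracting $y$ identifies $P_i$ with $P$ and leaves as interior exactly the interior of $(E_i,P_i)$. Thus $(F/y,P)$ is a patch. This contradiction proves \ref{bothprivate}.

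Let $y$ and $u$ be private points of $P_1$ and $P_2$ that are in $E$. By Lemma~\ref{flex}(ii), we can replace $E_1$ by a trace with at least $w_1$ points that contains a point $s$ of $(P_1\cap P_2)-h$. The resulting rooted set $(F,P)$ has span $V_2$ and weight at least $w$. The point $y+u+s$ of $R$ is in none of $P$, $P_1$, and $P_2$, so it is not in $F$. We complete the proof by showing that $(F,P)$ is a patch.

Let $(X_1,X_2)$ be a fragment of $(F,P)$ of order at most two. If $R\subseteq X_2$, then, by (S1), it has order two and excess at most zero. Otherwise $X_2\cap R=P$, so $X_1$ contains the plane $Z=\sn{y,u,s}$. Hence the guts is the line $Z\cap P$. Let $X_2'=X_2+R$. Then $\dim X_2'=\dim X_2+1$ and $X_1\cap X_2'=Z$. Thus the only elements of $F$ in $X_2'-X_2$ are $y$, $u$, and $s$. If $X_2'=V_2$, then $(X_1,X_2)$ has excess zero. If not, then it has the same excess as $(X_1\cap U_2,X_2')$. The latter is a fragment with guts $Z\cap U_2=\sn{u,s}$, and its second side contains $R$. So its excess is at most zero, as required.
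\end{proof}

\begin{lemma}\label{rich}
Every patch of weight at least six is rich.
\end{lemma}

\begin{proof}
Let $(E,P)$ be a counterexample of least depth $\rho$. Its excess is positive, so, by Lemmas~\ref{basic}(i) and~\ref{four}(ii), $\rho\geq2$. It is not reducible, so it is tidy. By Lemma~\ref{tidy}, no plane is dense and no subpatch is rich. Hence every subpatch has weight at most five. By Lemma~\ref{reduce}, every interior element has degree at least three. Thus no fragment has order two, and Lemma~\ref{degrich} gives a contradiction.
\end{proof}

We turn next to matroids whose degrees are large. The first step is to see how two dense planes can be placed.

\begin{lemma}\label{planes}
Let $E$ be a vertically $5$-connected member of $\cM$ of rank at least five. Then each dense plane $P$ has exactly one point $z(P)$ outside $E$, and the following hold.
\begin{enumerate}
\item No two elements of $E-P$ have sum $z(P)$.
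\item If $P'$ is another dense plane, then $P$ and $P'$ have a common point, and all their common points are in $E$.
\item If $P'$ is another dense plane, then $z(P)+z(P')\notin E$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{tidy}(v), no vertically $4$-connected member of $\cM$ of rank at least four contains a plane. Applying this to $E$ gives the first assertion. Applying it to $E/y$, for each $y$ in $E-P$, gives (i).

Let $z=z(P)$ and $z'=z(P')$. If $z\in P'$, then $z=z'$, and two elements of $P'-P$ contradict (i). Thus $z\notin P'$ and $z'\notin P$.

\begin{sublemma}\label{two}
Suppose that, in a contraction of $E$, the images of $P$ and $P'$ are planes that meet in a line, and $y$ is an element of $(P+P')-(P\cup P')$. Then, in that contraction, $y\neq z+z'$. Moreover, if $z\in P'$ or $z'\in P$ there, then $z=z'$ there.
\end{sublemma}

The elements of $P'-P$ together with $y$ form the interior of an apex with root $P$. By Lemma~\ref{four}(i), $z$ is not an element. By symmetry, nor is $z'$, and the second assertion follows. If $y=z+z'$, then $z'\notin P$, so $y$ and the three elements of $P'-P$ have sum $z$. This contradicts Lemma~\ref{four}(i), so \ref{two} holds.

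By Lemma~\ref{link}, there is an independent subset $Y$ of $E$, skew to $P$ and to $P'$, whose contraction identifies these planes. Contract a maximal subset of $Y$ that is skew to $P+P'$. The rest of $Y$ becomes a basis of a common complement of $P$ and $P'$ in $P+P'$.

Suppose that $P$ and $P'$ have no common point. Then this basis consists of elements $y_i=p_i+p_i'$, where $(p_1,p_2,p_3)$ and $(p_1',p_2',p_3')$ are bases of $P$ and $P'$. Write $z=\sum\alpha_ip_i$ and $z'=\sum\alpha_i'p_i'$. If $\alpha_i=0$ or $\alpha_i'=0$ for some $i$, then contracting the two elements $y_j$ with $j\neq i$ and applying \ref{two} gives $\alpha=\alpha'$. If there is no such $i$, then again $\alpha=\alpha'$. Now choose $i$ with $\alpha_i=1$. After the other two elements $y_j$ are contracted, $y_i=z+z'$, contradicting \ref{two}. Thus (ii) holds.

Finally, suppose that $u=z+z'$ is in $E$. Then $u\notin P\cup P'$, so, by \ref{two}, $P\cap P'$ is a single point. As $E/u$ is vertically $4$-connected, we can apply Lemma~\ref{link} in $E/u$, and so choose $Y$ to contain $u$. The basis above is then $\{u,y\}$ for some $y$. Contracting $y$ contradicts \ref{two}.
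\end{proof}

\begin{lemma}\label{nok4}
Let $E$ be a vertically $4$-connected member of $\cM$ with a dense plane $P_0$. If every element of $E-P_0$ has degree at least three, then $r(E)\leq4$.
\end{lemma}

\begin{proof}
Let $E$ be a counterexample of least rank.

\begin{sublemma}\label{five}
$E$ is vertically $5$-connected.
\end{sublemma}

Let $(V_1,V_2)$ be a separation of order three with guts $Q$. By (S3), we may assume that $P_0\subseteq V_2$. By Lemma~\ref{tidy}(iv), $(E\cap V_2,Q)$ has an apex and has a trace $D$ with $|D|\geq6$. By (S1), (S3), and (S4), the set $(E\cap V_1)\cup D$ and the plane $Q$ satisfy the hypotheses of the lemma. Thus $\dim V_1=4$. By Lemma~\ref{four}(iii), $(E\cap V_1,Q)$ is an apex with at least ten elements. This contradicts Lemma~\ref{glue}, so \ref{five} holds.

\begin{sublemma}\label{six}
$r(E)\geq6$.
\end{sublemma}

Assume that $r(E)=5$, and let $z=z(P_0)$. Let $S_1$, $S_2$, and $S_3$ be the sets of elements in the three non-zero cosets of $P_0$, with sizes $n_1\leq n_2\leq n_3$. By \ref{five}, $n_1>0$. By Lemma~\ref{planes}(i), no $S_i$ contains two elements with sum $z$.

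For $s\in S_1$, the rooted set $(E/s,P_0)$ is an apex whose interior may be identified with $S_2\cup(S_3+s)$. By Lemma~\ref{four}(i), this set meets at most three cosets of $\sn{z}$, so $n_3\leq3$. It has at least four points, so it contains two with sum $z$. One of these is only in $S_2$ and the other is only in $S_3+s$. Therefore
\[3\leq d(s)=(n_1-1)+|S_2\cap(S_3+s)|\leq n_1+n_2-2.\]
Thus $n_1\geq2$ and $n_2=n_3=3$. For distinct $s$ and $s'$ in $S_1$, the sets $S_3+s$ and $S_3+s'$ meet the same three cosets of $\sn{z}$, namely those that meet $S_2$. As $s+s'\notin\sn{z}$, translation by $s+s'$ is an involution of these three cosets with no fixed point. This is impossible, so \ref{six} holds.

If an element $x$ is in no dense plane, then, by \ref{five}, \ref{six}, and Lemma~\ref{degree}, $E/x$ is a smaller counterexample. Hence every element is in a dense plane. For the rest of the proof, the letter $P$, with or without decoration, denotes a dense plane. Two dense planes are \emph{adjacent} if they meet in a line.

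\begin{sublemma}\label{opp}
If $w\in P$ and $v\in P'-P$, and $\{w,v,w+v\}$ is a triangle of $E$, then $w+z(P)\notin P'$.
\end{sublemma}

Otherwise $w+v+z(P)$ is a point of $P'$. By Lemma~\ref{planes}(i), it is not an element, so it is $z(P')$. This contradicts Lemma~\ref{planes}(iii).

\begin{sublemma}\label{another}
If $P\neq P_0$, then every element of $P$ is in another dense plane. Moreover, some two dense planes are adjacent.
\end{sublemma}

First let $\{w,v,w+v\}$ be a triangle with $w\in P-P'$ and $v\in P'-P$. Take an element $t$ of $P\cap P'$. By \ref{opp} and symmetry, $t+w\neq z(P)$ and $t+v\neq z(P')$, so $t+w$ and $t+v$ are elements. Thus $\sn{t,w,v}$ is a dense plane that contains $w$ and is adjacent to $P$.

Now let $w$ be an element of $P-P_0$. It is in only two triangles in $P$, so it is in a triangle $\{w,v,w+v\}$ with $v\notin P$. Choose $P'$ containing $v$. Either $w\in P'$, or the previous paragraph applies. This proves the first assertion. For the second, take a triangle $\{w,v,w+v\}$ in a dense plane $P''\neq P_0$, and choose $P$ and $P'$, different from $P''$, that contain $w$ and $v$, respectively. If either contains the triangle, then it is adjacent to $P''$. Otherwise the previous paragraph applies. Thus \ref{another} holds.

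\begin{sublemma}\label{adjacent}
Let $P$ and $P'$ meet in a line $L$. If $P''\neq P$ and $P''$ meets $P-L$, then $P''$ is adjacent to $P$, and $P''\cap P'$ is a single point of $L$.
\end{sublemma}

If $w$ is an element of $P-L$, then $w+z(P)\in L$. Hence, by \ref{opp}, the sum of an element of $P-L$ and an element of $P'-L$ is never an element. Suppose that $P''$ contains such elements $w$ and $v$. Then $z(P'')=w+v$. Translation by $w+v$ matches the four points of $P-L$ with the four points of $P'-L$, and at least two matched pairs consist of elements. Let $(w',v')$ be such a pair other than $(w,v)$. By Lemma~\ref{planes}(i), $v'\in P''$. Then $w+v$ and $w+v'$ are distinct points of $P''-E$, a contradiction. Hence $P''\cap P'\subseteq L$, and \ref{adjacent} follows from Lemma~\ref{planes}(ii).

By \ref{another}, there are adjacent planes $P$ and $P'$ with $P\neq P_0$. By \ref{another} and \ref{adjacent}, each of the three elements of $P-P'$ lies in a plane adjacent to $P$. No line contains all three. Thus there are dense planes $P_1$, $P_2$, and $P_3$ that meet $P$ in distinct lines $L_1$, $L_2$, and $L_3$. These lines are triangles of the copy $E\cap P$ of $M(K_4)$, so they have no common point.

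We may assume that $P_3\neq P_0$. As above, some $P_4$ meets $P_3$ in a line $L_4\neq L_3$. This line does not contain both $L_1\cap L_3$ and $L_2\cap L_3$, so we may assume that it avoids the first. By \ref{adjacent} applied to $(P,P_3,P_1)$, the planes $P_1$ and $P_3$ meet in a single point. By \ref{adjacent} applied to $(P_3,P_4,P_1)$, they are adjacent. This contradiction proves the lemma.
\end{proof}

\begin{lemma}\label{three}
Let $E$ be a vertically $4$-connected member of $\cM$ of rank at least five in which all degrees are at least three. Then $r(E)=5$, $|E|=15$, and all degrees equal three.
\end{lemma}

\begin{proof}
We use induction on the rank. By Lemma~\ref{nok4}, no plane is dense. Suppose that $(V_1,V_2)$ is a separation of order three with guts $Q$. By Lemmas~\ref{basic}(i) and~\ref{degrich}, $(E\cap V_2,Q)$ has an apex and is rich. As in the proof of \ref{five}, Lemma~\ref{nok4} gives $\dim V_1=4$, and Lemmas~\ref{four}(iii) and~\ref{glue} give a contradiction. Hence $E$ is vertically $5$-connected.

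For each element $x$, the set $E/x$ is vertically $4$-connected. By Lemma~\ref{degree}, all its degrees are at least three, and one is at least four. By induction, $E/x$ has rank four. By Lemma~\ref{c12}, it is $C_{12}$ or a single-element deletion of $C_{12}$, so its degrees are at most four. Thus $d(y)+d(x+y)\leq6$ for every triangle $\{x,y,x+y\}$. Hence all degrees in $E$ equal three, and $|E|$ is $15$ or $16$.

Assume that $|E|=16$, so every single-element contraction is $C_{12}$. Fix an element $x$. The line missing from $E/x$ lifts to a plane $P$ with $E\cap P=\{x\}$. Let $S_1$, $S_2$, and $S_3$ be the sets of elements in the non-zero cosets of $P$. For $s\in S_1$, the number of elements of $E/s$ outside $P$ is $|S_2\cup(S_3+s)|$. This number is even, as $C_{12}$ has six or eight elements outside each plane. Thus the parity of $|S_2\cap(S_3+s)|$ does not depend on $s$. But, as $d(s)=3$, this intersection has two points if $s+x\in E$ and three otherwise. Since $S_1$ has four images in $E/x$, the number of triangles that contain $x$ and meet $S_1$ is zero or four. The same holds for $S_2$ and $S_3$, contradicting $d(x)=3$.
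\end{proof}

\begin{lemma}\label{root}
Let $(E,P)$ be a patch with excess $e$.
\begin{enumerate}
\item If $E\in\cM$, the root is dense, and $e\geq1$, then $|E\cap P|=6$, and $(E,P)$ has an apex with at least $e+3$ interior elements. In particular, $e\leq3$.
\item Let $(F,P)$ be a rich rooted set that has an apex. Suppose that the spans of $(E,P)$ and $(F,P)$ meet in $P$, that $E\cap P=F\cap P$, and that $E\cup F\in\cM$. Then $(E,P)$ has weight at most six.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that (i), for a given depth, implies (ii) for that depth. Suppose that the weight is at least seven. By Lemma~\ref{glue}, $P\not\subseteq E$, so $e\geq1$. Let $D$ be a trace of $(F,P)$ with $|D|\geq6$, and apply (i) to $(E\cup D,P)$. Only interior elements are contracted, so $(E,P)$ itself has an apex with at least $e+3$ interior elements. This apex has at least ten elements, contradicting Lemma~\ref{glue}.

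We prove (i) by induction on the depth. By Lemma~\ref{basic}(i), there is an apex. By Lemma~\ref{four}(i), $|E\cap P|=6$ and every apex of $(E,P)$ has at most six interior elements. The result is now immediate unless both $e$ and the depth are at least two. If $(E,P)$ is reducible, then the smaller patch has weight at least eight, and hence positive excess. By induction, its root has six elements, so its excess is at least $e$, and it has the required apex.

Assume that $(E,P)$ is not reducible. Then it is tidy and, by Lemma~\ref{tidy}(v), $E$ contains no plane. By Lemma~\ref{tidy}(iv) and part (ii) for smaller depths, every subpatch has weight at most six. By Lemma~\ref{reduce}, every interior element has degree at least three. Thus no fragment has order two and, by (S3), $E$ is vertically $4$-connected. This contradicts Lemma~\ref{nok4}.
\end{proof}

\section{Proofs of the Main Theorems}

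We prove a slightly stronger form of Theorem~\ref{density} that is suited to induction, and then deduce Theorems~\ref{main} and~\ref{growth}.

\begin{theorem}\label{strong}
Let $E$ be a vertically $3$-connected member of $\cM$ in which every separation of order two has a side of excess at most zero. Then $|E|\leq3r(E)$.
\end{theorem}

\begin{proof}
Let $E$ be a counterexample of least rank. By Lemma~\ref{c12}, $r(E)\geq5$.

\begin{sublemma}\label{bare}
Every separation of order two has a bare side.
\end{sublemma}

If not, then, by Lemma~\ref{fill}(ii), there is a separation $(V_1,V_2)$ of order two such that $V_1$ has excess at most zero and $E\cap V_1$ is dependent. Choose one with $V_2$ minimal, and let $L$ be its guts. By Lemma~\ref{fill}(i), the set $E'=(E\cap V_2)\cup L$ is in $\cM$, and $|E'|>3r(E')$. Let $(W_1,W_2)$ be a separation of $E'$ of order at most two, with $L\subseteq W_1$. Then $(W_1+V_1,W_2)$ is a separation of $E$ of the same order, so this order is two. By the choice of $V_2$, the side $W_1+V_1$ has positive excess. Hence $W_2$ has excess at most zero, both in $E$ and in $E'$. Thus $E'$ is a smaller counterexample, and \ref{bare} follows.

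\begin{sublemma}\label{nodense}
No plane is dense.
\end{sublemma}

If $P$ is dense, then, by \ref{bare}, $(E,P)$ is a patch. Its weight is at least ten, contradicting Lemma~\ref{root}(i).

Let $(V_1,V_2)$ be a separation of order three with guts $Q$. By (S1) and \ref{bare}, each $(E\cap V_i,Q)$ is a tidy patch. We call its weight $w_i$ the \emph{weight} of $V_i$, and we call $V_i$ \emph{small} if $w_i\leq5$. Observe that
\[w_1+w_2-|E\cap Q|=|E|-3r(E)+9\geq10.\]

\begin{sublemma}\label{small}
Every separation of order three has a small side, and every side that is not small is rich.
\end{sublemma}

The second assertion is Lemma~\ref{rich}. Suppose that neither side is small. If $w_1=6$, then replacing $E\cap V_1$ by a trace with at least six points gives a patch with dense root $Q$ and weight at least ten. This contradicts Lemma~\ref{root}(i). Thus $w_1\geq7$. By \ref{nodense}, $V_2$ has positive excess, so it has an apex. It is also rich, contradicting Lemma~\ref{root}(ii). Hence \ref{small} holds.

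\begin{sublemma}\label{nolong}
No small side contains a long circuit.
\end{sublemma}

Assume otherwise. Choose a separation $(V_1,V_2)$ of order three, with guts $Q$, such that $V_1$ is small, contains a long circuit, and has largest dimension subject to this. By Lemmas~\ref{tidy}(ii) and~\ref{flex}(ii), $(E\cap V_1,Q)$ has a trace $D$ that contains a $4$-circuit and satisfies $|D|\geq w_1$. The set $E'=(E\cap V_2)\cup D$ is in $\cM$, and $|E'|>3r(E')$. Thus it has a separation $(W_1,W_2)$, of order $k\leq2$, that violates the hypothesis of the theorem.

By (S1) and \ref{bare}, neither $W_i$ contains $Q$. Hence $W_1$ and $W_2$ meet $Q$ in distinct lines. Suppose $k=1$. By (S5) and \ref{bare}, each $W_i$ is a line of $Q$ or a bare side in $E$. If $j$ of them are bare, then $r(E')=3+j$ and $|E'|\leq7+3j$, a contradiction. Therefore $k=2$.

Put $R=Q+(W_1\cap W_2)$ and $(U_1,U_2,U_3)=(V_1,W_1,W_2)$. For each $i$, let $P_i=U_i\cap R$ and $E_i=E\cap U_i$. Then $\dim R=4$, and $P_1$, $P_2$, and $P_3$ are planes that meet pairwise in distinct lines through a point $h$. As before, each has two private points. For $i\in\{2,3\}$, either $U_i=P_i$, or, by (S5), $U_i$ is a side of a separation with guts $P_i$. In the second case, the opposite side properly contains $V_1$ and so is not small. By \ref{small}, that side is rich and $U_i$ is small. Using \ref{nodense} in the first case, we see that every $(E_i,P_i)$ has weight at most five.

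Let $e_i$ be the excess of $(E_i,P_i)$, and let $t_i$ be the number of private points of $P_i$ that are in $E$. The three depths sum to $r(E)-4$, so
\[e_1+e_2+e_3+|E\cap R|\geq13.\]
Every element of $E\cap R$ that is not a private point of $P_i$ lies in one of the other two planes. Thus the left-hand side is at most $e_i+t_i+5+5$. Hence $e_i+t_i\geq3$, and so $e_i\geq1$, for every $i$.

For $i\in\{2,3\}$, the side opposite $U_i$ is rich. Adjoining a trace of that side and applying Lemma~\ref{root}(i), we find that $(E_i,P_i)$ has an apex whose interior $S_i$ satisfies $e_i+3\leq|S_i|\leq6$. We may assume that $|S_2|\leq|S_3|$.

Consider two pairs of points of $P_1$, namely its private points and $(P_1\cap P_2)-h$. If both pairs avoid $E$, then $e_1\geq3$. Also $|P_1-E|\geq e_1+2$. Thus some subset $T$ of $P_1-E$ of size $e_1+1$ contains each of these pairs that avoids $E$. By Lemma~\ref{flex}(i), $(E_1,P_1)$ has a trace with at least $e_1$ points outside $E$ that contains a private point $y$ and a point $s$ of $(P_1\cap P_2)-h$. Replace $E_1$ by this trace, and replace the interiors of $E_2$ and $E_3$ by $S_2$ and $S_3$. The resulting set $F$ is in $\cM$, and $|F|\geq19$.

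Suppose that $|S_2|+|F\cap P_2|\geq10$. Contracting $y$ identifies $P_2$ with $P_3$. By Lemma~\ref{glue}, this common plane then has four elements, $|S_2|=6$, and the apex with interior $S_3$ is not rich. As $|S_3|\geq|S_2|$, this contradicts Lemma~\ref{four}(ii).

Thus the apex $(S_2\cup(F\cap P_2),P_2)$ has weight at most six. By Lemma~\ref{flex}(ii), we can replace it by a trace that contains a private point $u$ of $P_2$, obtaining a member $F'$ of $\cM$ with $|F'|\geq16$. Now $|F'\cap R|\geq10$ and, by Lemma~\ref{four}(i), $|F'\cap P_3|\leq6$. Thus $(F'\cap R)-P_3$ has at least four elements. It contains $y$, $u$, and $s$ but not $y+u+s$, so it spans $R$. By Lemma~\ref{glue}, $|F'\cap R|=10$, $|F'\cap P_3|=4$, and the apex with interior $S_3$ is not rich. But then $|S_3|=6$, which again contradicts Lemma~\ref{four}(ii). We conclude that \ref{nolong} holds.

Now let $x$ be any element. By (S2) and \ref{bare}, $E/x$ is vertically $3$-connected. Each of its separations of order two is the image of a separation of $E$ of order three. By \ref{small}, \ref{nolong}, and Lemma~\ref{basic}(iii), it therefore has a side of excess at most zero. By minimality, $|E/x|\leq3r(E)-3$, so $d(x)\geq3$. Thus there are no bare sides, and $E$ is vertically $4$-connected. Lemma~\ref{three} now gives $|E|=15=3r(E)$, a contradiction.
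\end{proof}

Theorem~\ref{density} is a special case of Theorem~\ref{strong}. For the next proof, we need Edmonds' theorem \cite{Edm} that the ground set of a matroid $N$ is a union of $k$ independent sets if and only if $|A|\leq k\,r_N(A)$ for every subset $A$.

\begin{proof}[Proof of Theorem~\ref{main}]
Let $M$ be a counterexample of least rank. We may assume that it is simple, and so is given by a set $E$ in $\cM$.

Suppose that a proper subset $X$ of $E$ maximizes $|X|-3r(X)$. Then $|A|\leq3r_{M/X}(A)$ for all $A\subseteq E-X$. Thus $r(X)<r(E)$, and $E-X$ is a union of sets $I_1$, $I_2$, and $I_3$, each independent modulo $\sn{X}$. By minimality, there is a linear map from $\sn{X}$ to $GF(2)^3$ that is non-zero on $X$. For each $i$, extend its $i$th coordinate to $\sn{E}$ so that it takes the value $1$ on $I_i$. The resulting map is non-zero on $E$, a contradiction.

Hence $E$ is the only maximizer. Comparing $E$ with the empty set gives $|E|>3r(E)$. Comparing it with the set of elements in a side of a separation shows that the other side has positive excess. Thus no side is bare.

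By Theorem~\ref{density}, $E$ has a separation of order at most two. Let $(V_1,V_2)$ be one of least order, with guts $L$. By Lemma~\ref{fill}, each $(E\cap V_i)\cup L$ is in $\cM$. By minimality, there is a linear map $\varphi_i$ from $V_i$ to $GF(2)^3$ that is non-zero on this set. Both maps are injective on $L$. After composing $\varphi_2$ with an automorphism of $GF(2)^3$, we may assume that they agree on $L$. They then extend to a linear map on $V_1+V_2$ that is non-zero on $E$. This contradiction proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{growth}]
Let $h(r)=\lfloor9r/2\rfloor-6$. Attaching $C_{12}$ across a triangle adds two to the rank and nine elements, while attaching $F_7$ adds one to the rank and four elements. Thus the matroids described in the theorem exist in every rank $r\geq3$ and have $h(r)$ elements.

To see that they are in $\cM$, let $E_1$ and $E_2$ be members of $\cM$ whose spans meet in a subspace all of whose points are in $E_1\cap E_2$. Every single-element contraction of $E_1\cup E_2$ is again a union of this form, and hence so is every contraction. As $K_5$ has no two disjoint bonds, $M(K_5)$ has no separation. Thus a copy of $M(K_5)$ in such a union would lie in one of the two parts. Hence $E_1\cup E_2\in\cM$.

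Now let $E\in\cM$ have rank $r\geq3$ and at least $h(r)$ elements. We show by induction on $r$ that $E$ is one of the matroids described. This is clear for $r=3$, and follows from Lemma~\ref{c12} for $r=4$. Let $r\geq5$. Then $h(r)>3r$, so, by Theorem~\ref{density}, a separation $(V_1,V_2)$ of least order has order $k\leq2$. Let $L$ be its guts and let $r_i=\dim V_i$.

By induction, every cocircuit of $E$ has at least $h(r)-h(r-1)\geq4$ elements. The interior of each side contains a cocircuit, so $r_i\geq3$ and neither side is bare. By Lemma~\ref{fill}, each $E_i=(E\cap V_i)\cup L$ is in $\cM$. Therefore
\[h(r)\leq|E|\leq|E_1\cup E_2|\leq h(r_1)+h(r_2)-(2^k-1)\leq\tfrac92(r+k)-11-2^k.\]
This is impossible when $k\leq1$. When $k=2$, it forces $E=E_1\cup E_2$ and $|E_i|=h(r_i)$ for each $i$, and it forces at most one of $r_1$ and $r_2$ to be odd. By induction, each $E_i$ is built from copies of $C_{12}$, together with one copy of $F_7$ exactly when $r_i$ is odd. Hence $E$ has the required form.
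\end{proof}

\end{document}
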